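\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,mathtools,hyperref,microtype}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{A Rankin--Selberg bound for the Selberg class in degree two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the coefficients of every function of degree $2$ in the Selberg class satisfy
$\sum_{p\le x}|a_p|^2/p\le(4+o(1))\log\log x$ and $\sum_{n\le x}|a_n|^2\le x(\log x)^{3+o(1)}$.
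The first estimate is an upper bound of the order predicted by Selberg's Conjecture~A, and $\zeta(s)^2$ shows that the constants $4$ and $3$ are optimal. The conductor and the gamma factor are arbitrary, and nothing is assumed about twists. The functional equation bounds the growth of the mean square by correlations of nearby coefficients. We control these by a new estimate for shifted products of multiplicative functions, which allows the values at primes to be as large as $p^{o(1)}$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\cS_2$ be the set of functions of degree $2$ in the Selberg class. These are the Dirichlet series $F(s)=\sum_{n\ge1}a_nn^{-s}$ with the following properties:
\begin{itemize}
\item $a_n\ll_\eps n^\eps$ for every $\eps>0$;
\item $\log F(s)=\sum_{n\ge2}b_nn^{-s}$ for $\Re(s)>1$, where $b_n$ is supported on prime powers and $b_n\ll n^\theta$ for some $\theta<\frac12$;
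\item $(s-1)^mF(s)$ is entire of finite order for some integer $m\ge0$, and
\begin{equation}\label{e:FE}
\Lambda(s)\coloneqq Q^s\prod_{j=1}^r\Gamma(\lambda_js+\mu_j)\,F(s)
\quad\text{satisfies}\quad
\Lambda(s)=\omega\,\overline{\Lambda(1-\bar s)},
\end{equation}
where $Q>0$, $|\omega|=1$, $\Re(\mu_j)\ge0$, $\lambda_j>0$ and $\lambda_1+\dots+\lambda_r=1$.
\end{itemize}
In particular, $a_n$ is multiplicative and $b_p=a_p$ for primes $p$.

Examples include products of two Dirichlet $L$-functions of primitive characters and $L$-functions of holomorphic newforms. Selberg \cite{Selberg92} conjectured that for each $F$ in his class there is an integer $n_F$ with
\begin{equation}\label{e:conjA}
\sum_{p\le x}\frac{|a_p|^2}{p}=n_F\log\log x+O(1).
\end{equation}
This is usually called Conjecture~A. The hypothesis on $a_n$ bounds the left side only by $O_\eps(x^\eps)$.

In degrees below $2$, the conjecture follows from the classification of the class in that range; see Conrey and Ghosh \cite{CG} and Kaczorowski and Perelli \cite{KP1,KP7}. For modular forms it comes from the method of Rankin \cite{Rankin} and Selberg \cite{Selberg40}. That method needs invariance under a group of finite covolume. Kaczorowski and Perelli \cite{KP22} classified the functions of degree $2$ and conductor $1$, and they have studied other conductors under hypotheses on character twists (see, for instance, \cite{KP26}). For a general $F\in\cS_2$ no such group is known. Even when the gamma factor is that of a modular form, a large conductor leads only to a Hecke group of infinite covolume \cite{Hecke}, and the axioms do not require the conductor to be rational. We know of no earlier improvement on the trivial bound that applies to all of $\cS_2$.

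Our main result is an upper bound of the conjectured order.

\begin{theorem}\label{thm:main}
Let $F\in\cS_2$. Then, as $x\to\infty$,
\[
\sum_{p\le x}\frac{|a_p|^2}{p}\le(4+o(1))\log\log x
\qquad\text{and}\qquad
\sum_{n\le x}|a_n|^2\le x(\log x)^{3+o(1)}.
\]
\end{theorem}
\noindent
Both inequalities are equalities for $F=\zeta^2$. The $o(1)$ terms can be removed if the coefficients are bounded by some divisor function $\tau_k$. This is the case when $F$ has a polynomial Euler product, of any degree $k$.

\begin{theorem}\label{thm:poly}
Let $F\in\cS_2$, and suppose that $|a_n|\le\tau_k(n)$ for some $k$ and all $n$. Then, for $x\ge3$,
\[
\sum_{p\le x}\frac{|a_p|^2}{p}\le4\log\log x+O_F(1)
\qquad\text{and}\qquad
\sum_{n\le x}|a_n|^2\ll_F x(\log x)^3.
\]
\end{theorem}
\noindent
Kaczorowski and Perelli \cite{KP03} deduced non-vanishing on the line $\Re(s)=1$ from a weak form of \eqref{e:conjA}. Theorem~\ref{thm:main} gives an unconditional bound for the number of zeros on that line.

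\begin{corollary}\label{cor:zeros}
Every $F\in\cS_2$ satisfies $\sum_{\gamma\in\R}\bigl(\ord_{s=1+i\gamma}F(s)\bigr)^2\le4$. In particular, $F$ has at most four zeros with $\Re(s)=1$.
\end{corollary}

These results fall short of the full Conjecture~A for $\cS_2$. We obtain no lower bound in \eqref{e:conjA}, and we do not prove that $n_F$ exists.

\subsection*{Remarks}
\begin{itemize}
\item Theorems~\ref{thm:main} and~\ref{thm:poly} use the Euler product only through the multiplicativity of $|a_n|$. The condition $\theta<\frac12$ enters only in Corollary~\ref{cor:zeros}.
\item The known elements of $\cS_2$ satisfy $|a_p|\le2$. Theorem~\ref{thm:main} says that the functional equation forces this bound in logarithmic mean square, whatever the shape of the Euler factors.
\item The idea of estimating a shifted convolution sum by taking absolute values and sieving is due to Holowinsky \cite{Holowinsky}. Our use of the large sieve is the familiar treatment of bilinear forms in theorems of Bombieri--Vinogradov type; see Motohashi \cite{Motohashi}.
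\end{itemize}

\subsection*{Paper outline}
After describing the mechanism informally, we state in \S\ref{ss:corr} the arithmetic input, Theorem~\ref{thm:corr}. It is proved in \S\ref{s:corr}. In \S\ref{s:main} we derive an inequality from the functional equation, and deduce the three results above.

\subsection*{Guiding heuristic: diagonal vs off-diagonal}
Nothing in this subsection is used in the proofs. Write $m(u)$ for the average of $|a_n|^2$ over $n\asymp e^u$. At height $t$, the functional equation exchanges the part of the Dirichlet series with $n\asymp X$ and the part with $n\asymp(ct)^2/X$, where $c$ is a constant. In degree $2$ we can choose the two lengths to be different, yet both comparable to $t$. The mean squares of the two parts in $t$ then involve essentially only the products $a_n\overline{a_{n+h}}$ with $h$ bounded. Since these mean squares agree, $m'(u)$ is at most a constant times the average of $|a_na_{n+h}|$ over small $h\ne0$.

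Suppose that $|a_p|=k>1$ for all $p$. Then $m(u)\approx u^{k^2-1}$. The factorizations of $n$ and $n+h$ should be independent, so the average of $|a_na_{n+h}|$ should be about $u^{2k-2}$. This forces $k^2-2\le2k-2$, that is, $k\le2$.

The difficulty is to prove the required independence when all we know is $a_p=p^{o(1)}$. The mass of $|a_n|^2$ could then lie on a very thin set of integers, and a loss of $n^{o(1)}$ would swamp any saving of a power of $\log n$.

\subsection{The correlation theorem}\label{ss:corr}
Let $w:\N\to[0,\infty)$ be a multiplicative function with $w(n)\ll_\eps n^\eps$ for every $\eps>0$. For $\sigma>0$ and $h\in\N$, put
\begin{equation}\label{e:DC}
D(\sigma)\coloneqq\sum_{n\ge1}\frac{w(n)^2}{n^{1+\sigma}},
\qquad
C_h(\sigma)\coloneqq\sum_{n\ge1}\frac{w(n)w(n+h)}{(n(n+h))^{(1+\sigma)/2}}.
\end{equation}
The Cauchy--Schwarz inequality gives $C_h(\sigma)\le D(\sigma)$. We improve on this when $w$ is large at the primes.

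\begin{theorem}[Correlation]\label{thm:corr}
Let $w$ be as above, and let $0<\eps<\frac14$. Uniformly for $x\ge3$, $0<\sigma\le1$ and $h\in\N$,
\[
C_h(\sigma)\ll_{w,\eps}h\,(\log x)^{1+\eps}D(\sigma)
\exp\biggl(-\Bigl(\frac12-\eps\Bigr)\sum_{p\le x}\frac{w(p)^2}{p^{1+\sigma}}\biggr).
\]
\end{theorem}

For $w=\tau_2$, $h=1$ and $\sigma=1/\log x$, the two sides agree up to a factor $(\log x)^{O(\eps)}$. The sieve bounds of Nair and Tenenbaum \cite{NT}, Holowinsky \cite{Holowinsky} and Henriot \cite{Henriot} are more precise when they apply, but they require $w(p)$ to be bounded.

\section{Proof of Theorem~\ref{thm:corr}}\label{s:corr}

We fix $w$ and $\eps$; implied constants in this section depend on nothing else. Put
\[
\nu_p\coloneqq\frac{w(p)^2}{p^{1+\sigma}},\qquad
D_p\coloneqq\sum_{j\ge0}\frac{w(p^j)^2}{p^{j(1+\sigma)}},\qquad
\PP(n)\coloneqq\frac{w(n)^2}{n^{1+\sigma}D(\sigma)}.
\]
Then $\PP$ is a probability measure on $\N$, whose expectation we denote by $\EE$. The exponents of the different primes in $n$ are independent under $\PP$, and $\PP(p\parallel n)=\nu_p/D_p$. The quantity to be bounded is
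\begin{equation}\label{e:affinity}
\frac{C_h(\sigma)}{D(\sigma)}=\sum_{n\ge1}\sqrt{\PP(n)\PP(n+h)}.
\end{equation}
There are three steps.
\begin{enumerate}
\item \emph{Blocks} (\S\ref{ss:blocks}). We cut the primes into blocks, in each of which a $\PP$-random integer has about $K$ prime factors. The aim is to save nearly $e^{-K/2}$ per block.
\item \emph{Equidistribution} (\S\ref{ss:sieve}). If $n$ has eight prime factors in each of certain blocks, then $n+h$ has no more divisors from those blocks than an ordinary integer, up to an acceptable loss. To treat the characters of conductor $q$ we use only a factor of $n$ of size $q^{O(1)}$. The loss from the size of $w$ is then a small power of $q$, rather than of $n$, and the large sieve absorbs it.
\item \emph{Conclusion} (\S\ref{ss:conclusion}). We apply the Cauchy--Schwarz inequality with a truncated divisor function as weight.
\end{enumerate}

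\subsection{Blocks}\label{ss:blocks}
Choose an integer $K\ge512$ with
\begin{equation}\label{e:K}
\tfrac12K-10\log K\ge(\tfrac12-\eps)(K+3),
\end{equation}
and put $\eta=\frac13e^{-K}$ and $M=2K(1+\eta^{-1})$. Next choose a positive integer $R$, a number $H\ge8$ and a number $\delta$, in this order, such that
\begin{equation}\label{e:RH}
(1+\eta)^{R-1}\ge M,\qquad K(R+1)\le\eps\log H,\qquad \delta=\frac1{32H}.
\end{equation}
Finally, let $y_0\ge3$ be sufficiently large in terms of these parameters and $w$. By the hypothesis on $w$ and Mertens' theorem, we may assume that
\begin{equation}\label{e:y0a}
\nu_p\le p^{\delta-1}\ \text{ and }\ D_p\le1+\frac1K\quad(p>y_0),
\qquad
\sum_{y\le p\le y^{1+\eta}}\frac1{p-1}\le2\eta\quad(y>y_0),
\end{equation}
for all $\sigma\in(0,1]$. We may also assume that
\begin{equation}\label{e:y0b}
y_0^\delta\ge24,\qquad y_0^{-1/4}\le\eta,\qquad \sum_{l\ge0}y_0^{-(1+\eta)^l/4}\le1.
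\end{equation}

List the primes $p\in(y_0,x]$ with $p\nmid h$ in increasing order. Cut the list into consecutive \emph{blocks} $B_1,\dots,B_J$ with
\[
K\le\sum_{p\in B_i}\frac{\nu_p}{D_p}<K+1,
\]
leaving a remainder on which the sum is less than $K$. We allow $J=0$. By \eqref{e:y0a},
\begin{equation}\label{e:mass}
\sum_{p\in B_i}\nu_p\le K+3\le2K,
\qquad
\sum_{p\le x}\nu_p\le(K+3)J+\#\{p:p\mid h\}+O(1).
\end{equation}

Let $r_i(n)$ be the number of $p\in B_i$ with $p\parallel n$. Independence gives $\EE z^{r_i}\le e^{-(1-z)K}$ for $0<z\le1$. Taking $z=1/K$ and $z=1/2$, we get
\begin{equation}\label{e:prob}
\PP(r_i\le7)\le eK^7e^{-K},
\qquad
\EE\,2^{-\min(r_i,K)}\le e^{-K/2}+2^{-K}\le2e^{-K/2}.
\end{equation}

Write $y_i=\min B_i$ and $z_i=\max B_i$. We identify blocks with their indices. Call $i$ \emph{narrow} if $z_i\le y_i^{1+\eta}$, and \emph{wide} otherwise. Given $I\subseteq\{1,\dots,J\}$, let $\cN=\cN(I)$ be the set of narrow blocks in $I$. Let $\cA=\cA(I)$ be the set of wide $i\in I$ for which there is a wide $i^*\in I$ with
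\begin{equation}\label{e:partner}
y_{i^*}\ge z_i^M\qquad\text{and}\qquad z_{i^*}\le y_i^H.
\end{equation}
We fix one such $i^*$ for each $i\in\cA$.

\begin{lemma}\label{lem:unused}
For every $I$, we have
\[
|I|-|\cN|-|\cA|\le(R+1)\Bigl(\frac{\log\log x}{\log H}+1\Bigr).
\]
\end{lemma}

\begin{proof}
At most $\log\log x/\log H+1$ of the intervals $(y_0^{H^l},y_0^{H^{l+1}}]$, $l\ge0$, meet $(y_0,x]$. The same number bounds the number of blocks not contained in a single interval.

Let $i\in I$ be a wide block inside one interval, and suppose that at least $R$ wide blocks of $I$ follow it inside that interval. Let $i^*$ be the $R$-th of these. At least $R-1$ wide blocks lie between $i$ and $i^*$, so
\[
\log y_{i^*}\ge(1+\eta)^{R-1}\log z_i\ge M\log z_i.
\]
Also $z_{i^*}\le y_i^H$, since both blocks lie in the same interval. Hence $i\in\cA$. Each interval therefore contains at most $R$ wide blocks of $I\setminus\cA$.
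\end{proof}

\subsection{Equidistribution}\label{ss:sieve}
Fix $I$. Let $\cD$ be the set of squarefree integers that have exactly one prime factor in each block of $\cN$, at most $K$ prime factors in each block of $\cA$, and no other prime factors. For a Dirichlet character $\chi$, put
\[
P_i(\chi)\coloneqq\sum_{p\in B_i}\nu_p\chi(p),
\]
so that $|P_i(\chi)|\le2K$ by \eqref{e:mass}. We use the multiplicative large sieve \cite[Theorem~7.13]{IK}: for $Z,N\ge1$ and any complex numbers $c_m$,
\begin{equation}\label{e:LS}
\sum_{q\le Z}\ \sum_{\substack{\psi\bmod q\\ \text{primitive}}}\Bigl|\sum_{N\le m<2N}c_m\psi(m)\Bigr|^2\ll(Z^2+N)\sum_{N\le m<2N}|c_m|^2,
\end{equation}
with an absolute implied constant.

\begin{lemma}\label{lem:characters}
We have
\[
T\coloneqq\sum_{d\in\cD}\frac1{\varphi(d)}\sum_{\chi\bmod d}\ \prod_{i\in I}|P_i(\chi)|^8
\ll(2K)^{8|I|}e^{-K|\cN|}\log x.
\]
\end{lemma}

\begin{proof}
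Let $\chi\bmod d$ be induced by the primitive character $\psi\bmod q$, and write $d=qf$. Let $\cN'\subseteq\cN$ be the set of narrow blocks containing a prime factor of $q$. Let $j$ be the last block of $\cA$ containing a prime factor of $q$. If there is no such block, put $j=0$ and read $y_j$, $z_j$ and $P_{j^*}(\chi)$ as $1$. Set
\[
Y=y_j\prod_{i\in\cN'}y_i,\qquad Z=z_j^{M/2}\prod_{i\in\cN'}y_i^2.
\]
We claim that the terms of $T$ with a given triple $(f,\cN',j)$ contribute at most
\begin{equation}\label{e:claim}
\frac{(2K)^{8|I|}}{\varphi(f)Y^{1/4}}.
\end{equation}
If $\cN'=\emptyset$ and $j=0$, then $q=Y=1$ and the claim is clear. Otherwise $Y>y_0$.

The primes dividing $q$ are odd, so $\varphi(q)\ge q^{1/2}\ge Y^{1/2}$. If $i$ is the $l$-th wide block before $j$, then $\log z_i\le(1+\eta)^{-l}\log z_j$. Thus the part of $q$ coming from $\cA$ is at most $z_j^{K(1+1/\eta)}=z_j^{M/2}$, and $q\le Z$.

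Since $j^*$ is wide, it does not belong to $\cN'$. Bounding the remaining factors trivially gives
\[
\prod_{i\in I}|P_i(\chi)|^8\le(2K)^{8|I|}|G(\psi)|^2,
\qquad
G(\psi)\coloneqq P_{j^*}(\chi)\prod_{i\in\cN'}P_i(\chi)^4=\sum_mc_m\psi(m).
\]
Here $P_i(\chi)=\sum_{p\in B_i,\,p\nmid f}\nu_p\psi(p)$, so the coefficients $c_m$ depend on the triple $(f,\cN',j)$ but not on $q$ or $\psi$. By \eqref{e:partner} and $H\ge8$, they are supported on $Z^2\le m\le Y^H$. By \eqref{e:y0a} and \eqref{e:y0b},
\[
0\le c_m\le24^{|\cN'|}m^{\delta-1}\le m^{2\delta-1}
\]
on this support. Split the sum over $m$ into $O(H\log Y)$ ranges $[N,2N)$ with $Z^2\le N\le Y^H$. On each range, the right side of \eqref{e:LS} is $O(Y^{4\delta H})=O(Y^{1/8})$. By the Cauchy--Schwarz inequality,
\[
\sum_{q\le Z}\ \sum_{\substack{\psi\bmod q\\ \text{primitive}}}|G(\psi)|^2\ll(H\log Y)^2Y^{1/8}
\]
with an absolute implied constant. As $Y>y_0$ and $y_0$ is large, the left side is at most $Y^{1/4}$. Together with $\varphi(d)\ge\varphi(f)Y^{1/2}$, this proves \eqref{e:claim}.

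The integer $f$ has exactly one prime factor in each block of $\cN\setminus\cN'$, and its other prime factors lie in blocks of $\cA$. By \eqref{e:y0a} and Mertens' theorem,
\[
\sum_f\frac1{\varphi(f)}\le(2\eta)^{|\cN\setminus\cN'|}\prod_{p\le x}\Bigl(1+\frac1{p-1}\Bigr)\ll(2\eta)^{|\cN\setminus\cN'|}\log x.
\]
Summing \eqref{e:claim} over $\cN'$ and $j$ as well, we find that
\[
T\ll(2K)^{8|I|}\bigl(2\eta+y_0^{-1/4}\bigr)^{|\cN|}\Bigl(1+\sum_{j\in\cA}y_j^{-1/4}\Bigr)\log x.
\]
If $j$ is the $l$-th wide block, then $y_j\ge y_0^{(1+\eta)^{l-1}}$. The lemma now follows from \eqref{e:y0b} and $3\eta=e^{-K}$.
\end{proof}

Define the weight
\[
g(n)=g_I(n)\coloneqq\prod_{i\in\cA}2^{\min(r_i(n),K)}.
\]

\begin{lemma}\label{lem:onesided}
Let $L\subseteq\{1,\dots,J\}\setminus I$, and let $h'\in\{h,-h\}$. Let $\Omega$ be the set of $n\ge1$ such that $n+h'\ge1$ and
\[
r_i(n)\ge8\ \text{ and }\ r_i(n+h')\ge8\quad(i\in I),
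\qquad
r_i(n)\le7\quad(i\in L).
\]
Then
\[
\sum_{n\in\Omega}\PP(n)\frac{g(n+h')}{g(n)}
\ll K^{9J}\exp\Bigl(-K|L|-K|\cN|-\frac K2|\cA|\Bigr)\log x.
\]
\end{lemma}

\begin{proof}
Let $n\in\Omega$. In each block of $\cN$ choose one prime factor of $n+h'$, and in each block $i\in\cA$ choose $\min(r_i(n+h'),K)$ of them. Multiplying the former primes by any subset of the latter gives a divisor of $n+h'$ that lies in $\cD$. Hence
\[
g(n+h')\le\#\{d\in\cD:d\mid n+h'\}.
\]

Next, for each $i\in I$ choose eight distinct primes $p_{i,1},\dots,p_{i,8}\in B_i$ that exactly divide $n$. Let $a$ be the product of all these primes, and write $n=ab$. Then $(a,b)=1$, so $\PP(n)=\PP(b)\prod_{i,l}\nu_{p_{i,l}}$. Moreover, $g(n)\ge g(b)$, and $r_i(b)=r_i(n)\le7$ for $i\in L$. By positivity, the sum in the lemma is at most
\begin{equation}\label{e:ab}
\sum_{\substack{b\ge1\\ r_i(b)\le7\ (i\in L)}}\frac{\PP(b)}{g(b)}
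\sum_{d\in\cD}\ \sum_{\substack{(p_{i,l})\\ ab\equiv-h'\bmod d}}\ \prod_{i,l}\nu_{p_{i,l}}.
\end{equation}
Here $(p_{i,l})$ runs through all of $\prod_{i\in I}B_i^8$, with no distinctness or coprimality conditions, and $a=\prod_{i,l}p_{i,l}$.

No block contains a prime factor of $h$, so $(d,h')=1$ for $d\in\cD$. By orthogonality, the innermost sum equals
\[
\frac1{\varphi(d)}\sum_{\chi\bmod d}\chi(b)\overline{\chi}(-h')\prod_{i\in I}P_i(\chi)^8.
\]
Its sum over $d$ is therefore at most $T$, for every $b$. By independence and \eqref{e:prob}, the quantity \eqref{e:ab} is at most
\[
\bigl(eK^7e^{-K}\bigr)^{|L|}\bigl(2e^{-K/2}\bigr)^{|\cA|}\,T.
\]
We finish by applying Lemma~\ref{lem:characters}, noting that $eK^7\le K^9$ and $2(2K)^8\le K^9$.
\end{proof}

\subsection{Conclusion}\label{ss:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
Each $n\ge1$ determines a partition $\{1,\dots,J\}=I\sqcup L\sqcup L'$, where
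\[
I=\{i:r_i(n)\ge8\text{ and }r_i(n+h)\ge8\},\qquad L=\{i:r_i(n)\le7\}.
\]
For $i\in L'$ we then have $r_i(n+h)\le7$. Fix one of the $3^J$ partitions, and let $\sum'$ denote summation over the integers $n$ that determine it. With $g=g_I$, the Cauchy--Schwarz inequality gives
\[
{\sum}'\sqrt{\PP(n)\PP(n+h)}
\le\Bigl({\sum}'\PP(n)\frac{g(n+h)}{g(n)}\Bigr)^{1/2}
\Bigl({\sum}'\PP(n+h)\frac{g(n)}{g(n+h)}\Bigr)^{1/2}.
\]
Apply Lemma~\ref{lem:onesided} with $(L,h)$ to the first factor, and with $(L',-h)$ to the second. The product is
\[
\ll K^{9J}\exp\Bigl(-\frac K2\bigl(|L|+|L'|+|\cN|+|\cA|\bigr)\Bigr)\log x
\ll K^{9J}e^{-KJ/2}(\log x)^{1+\eps},
\]
where the last step uses Lemma~\ref{lem:unused} and \eqref{e:RH}. Summing over the partitions, and using \eqref{e:affinity} and \eqref{e:K}, we obtain
\[
\frac{C_h(\sigma)}{D(\sigma)}\ll K^{10J}e^{-KJ/2}(\log x)^{1+\eps}
\le e^{-(\frac12-\eps)(K+3)J}(\log x)^{1+\eps}.
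\]
The theorem follows from \eqref{e:mass}, because $\exp\bigl(\frac12\#\{p:p\mid h\}\bigr)\le h$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{s:main}

Fix $F\in\cS_2$, and define $D(\sigma)$ and $C_h(\sigma)$ by \eqref{e:DC} with $w(n)=|a_n|$. Implied constants may depend on $F$ and $\eps$. We first show that \eqref{e:FE} bounds $D(\sigma)$ in terms of the $C_h(\sigma)$. Comparison with Theorem~\ref{thm:corr} then gives Theorem~\ref{thm:main}. The last two subsections treat Theorem~\ref{thm:poly} and Corollary~\ref{cor:zeros}.

Since $a_n\ll n^\eps$, expanding the Euler product of $D$ gives
\begin{equation}\label{e:logD}
\log D(\sigma)=\sum_p\frac{|a_p|^2}{p^{1+\sigma}}+O(1)\qquad(0<\sigma\le1).
\end{equation}
We also use two standard consequences of \eqref{e:FE} and the Phragm\'en--Lindel\"of principle: $F$ has polynomial growth in vertical strips away from $s=1$, and
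\begin{equation}\label{e:convexity}
F(\tfrac12+it)\ll(1+|t|)^{\frac12+\eps}.
\end{equation}

\subsection{The functional equation and the mean square}
Fix a smooth function $V:(0,\infty)\to[0,1]$ that is supported in $[\frac14,4]$, equals $1$ on $[\frac12,2]$, and satisfies $V(y)=V(1/y)$. Put
\[
S(X,t)\coloneqq\sum_{n\ge1}\frac{a_n}{n^{1/2+it}}V\Bigl(\frac nX\Bigr),
\qquad
c\coloneqq Q\prod_{j=1}^r\lambda_j^{\lambda_j}.
\]

\begin{lemma}\label{lem:reflection}
For $t\ge2$ we have $|S(2ct,t)|=|S(ct/2,t)|+O(t^{-2/5})$.
\end{lemma}

\begin{proof}
The Mellin transform $\widetilde V(z)=\int_0^\infty V(y)y^{z-1}\,dy$ is entire and decays rapidly in vertical strips. By the symmetry of $V$, it is real on the imaginary axis. Write $S(X,t)$ as an inverse Mellin integral on $\Re(z)=1$, and move the contour to $\Re(z)=0$. For $X\asymp t$ this gives
\begin{equation}\label{e:mellin}
S(X,t)=\frac1{2\pi}\int_\R F(\tfrac12+it+iv)\widetilde V(iv)X^{iv}\,dv+O(t^{-1}),
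\end{equation}
where the error accounts for the possible pole at $z=\frac12-it$.

On the critical line, \eqref{e:FE} reads $F(\frac12+iu)=e^{-i\phi(u)}\overline{F(\frac12+iu)}$, where $\phi$ is smooth and real. By Stirling's formula and $\sum_j\lambda_j=1$,
\[
\phi'(u)=2\log Q+2\sum_{j=1}^r\lambda_j\Re\frac{\Gamma'}{\Gamma}\bigl(\lambda_j(\tfrac12+iu)+\mu_j\bigr)=2\log(cu)+O(u^{-1})\qquad(u\ge1).
\]
Hence, for $|v|\le t/2$,
\[
e^{-i\phi(t+v)}=e^{-i\phi(t)}(ct)^{-2iv}+O\Bigl(\frac{1+v^2}{t}\Bigr).
\]
This estimate holds trivially for $|v|>t/2$. Insert it in \eqref{e:mellin} with $X=2ct$, and bound the error by \eqref{e:convexity}. We get
\[
S(2ct,t)=\frac{e^{-i\phi(t)}}{2\pi}\int_\R\overline{F(\tfrac12+it+iv)}\,\widetilde V(iv)(ct/2)^{-iv}\,dv+O(t^{-2/5}).
\]
By \eqref{e:mellin} with $X=ct/2$, the right side is $e^{-i\phi(t)}\overline{S(ct/2,t)}+O(t^{-2/5})$.
\end{proof}

\begin{proposition}\label{prop:growth}
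For $X\ge1$,
\begin{equation}\label{e:dyadic}
\sum_{X\le n\le2X}\frac{|a_n|^2}{n}\ll1+\sum_{h\ge1}\frac1{h^3}\sum_{\substack{n\ge1\\ n+h\le16X}}\frac{|a_na_{n+h}|}{\sqrt{n(n+h)}}.
\end{equation}
Consequently, for $0<\sigma\le1$ and $x\ge3$,
\begin{align}
\sigma D(\sigma)&\ll1+\sum_{h\ge1}h^{-3}C_h(\sigma),\label{e:laplace}\\
\frac1x\sum_{n\le x}|a_n|^2&\ll1+\sum_{h\ge1}h^{-3}C_h(1/\log x).\label{e:pointwise}
\end{align}
\end{proposition}

\begin{proof}
For $T\ge8$ and $y\in\{\frac12,2\}$, let
\[
W(y,T)=\int_0^\infty|S(yct,t)|^2\,V\Bigl(\frac tT\Bigr)\frac{dt}t.
\]
Expanding the square and substituting $t=Tu$, we have
\[
W(y,T)=\sum_{n,n'}\frac{a_n\overline{a_{n'}}}{\sqrt{nn'}}
\int_0^\infty V\Bigl(\frac n{ycTu}\Bigr)V\Bigl(\frac{n'}{ycTu}\Bigr)V(u)\,e^{iuT\log(n'/n)}\,\frac{du}u.
\]
Put $X=cT/2$. Only $n,n'\in[X/16,64X]$ contribute, and for these $T|\log(n'/n)|\asymp|n-n'|$. If $n\ne n'$, three integrations by parts bound the integral by $O(|n-n'|^{-3})$. Therefore
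\[
W(y,T)=m(ycT)+O(E(X)),
\]
where
\begin{gather*}
m(X)=\sum_{n\ge1}\frac{|a_n|^2}nU\Bigl(\frac nX\Bigr),
\qquad
U(\xi)=\int_0^\infty V(\xi/u)^2V(u)\,\frac{du}u,\\
E(X)=\sum_{h\ge1}\frac1{h^3}\sum_{X/16\le n\le64X-h}\frac{|a_na_{n+h}|}{\sqrt{n(n+h)}}.
\end{gather*}
In particular $W(y,T)\ll T^\eps$. Lemma~\ref{lem:reflection} and Minkowski's inequality give
\[
W(2,T)^{1/2}-W(\tfrac12,T)^{1/2}\ll T^{-2/5},
\]
so $W(2,T)-W(\frac12,T)\ll T^{-1/3}$. We conclude that
\[
m(4X)-m(X)\ll X^{-1/3}+E(X)\qquad(X\ge4c).
\]
Apply this with $X/4,X/16,\dots$ in place of $X$, for as long as the argument is at least $4c$, and add the results. Each $n$ occurs in boundedly many of the sums $E$, so $m(X)$ is bounded by the right side of \eqref{e:dyadic}. Since $U\ge0$ everywhere and $U\ge\log2$ on $[1,2]$, this proves \eqref{e:dyadic}.

For \eqref{e:laplace}, multiply \eqref{e:dyadic} by $X^{-\sigma}$, sum over $X=2^l$ with $l\ge0$, and use
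\[
\sum_{l:\,16\cdot2^l\ge n+h}2^{-l\sigma}\ll\sigma^{-1}(n+h)^{-\sigma}\le\sigma^{-1}(n(n+h))^{-\sigma/2}.
\]
For \eqref{e:pointwise}, note that when $X\le x$ the inner sum in \eqref{e:dyadic} is $O(C_h(1/\log x))$. Multiply \eqref{e:dyadic} by $X$ and sum over $X=2^l\le x$.
\end{proof}

\subsection{Comparison of the two estimates}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $0<\eps<\frac14$ and $x\ge3$. Put
\[
\sigma=(\log x)^{-1-\eps},\qquad A=\sum_{p\le x}\frac{|a_p|^2}{p^{1+\sigma}}.
\]
Then $D(\sigma)\gg e^A$ by \eqref{e:logD}. Dividing \eqref{e:laplace} by $D(\sigma)$ and applying Theorem~\ref{thm:corr}, we get
\[
(\log x)^{-1-\eps}\ll e^{-A}+(\log x)^{1+\eps}e^{-(\frac12-\eps)A}\ll(\log x)^{1+\eps}e^{-(\frac12-\eps)A}.
\]
Thus $(\frac12-\eps)A\le(2+2\eps)\log\log x+O(1)$. For $p\le x$ we have $p^\sigma\le\exp((\log x)^{-\eps})=1+o(1)$. As $\eps$ is arbitrary, the first assertion follows.

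By partial summation, the first assertion implies
\begin{equation}\label{e:abel}
\sum_p\frac{|a_p|^2}{p^{1+\sigma}}\le(4+o(1))\log\frac1\sigma\qquad(\sigma\to0^+).
\end{equation}
Now take $\sigma=1/\log x$, and define $x'$ by $\log x'=(\log x)^{1+\eps}$. By \eqref{e:abel},
\[
\sum_{p>x'}\frac{|a_p|^2}{p^{1+\sigma}}\le\exp\bigl(-\tfrac12(\log x)^\eps\bigr)\sum_p\frac{|a_p|^2}{p^{1+\sigma/2}}\ll1.
\]
So the sum over $p\le x'$ is $\log D(\sigma)+O(1)$, by \eqref{e:logD}. Theorem~\ref{thm:corr}, with $x'$ in place of $x$, gives
\[
C_h(\sigma)\ll h(\log x')^{1+\eps}D(\sigma)^{\frac12+\eps}\ll h(\log x)^{3+10\eps},
\]
since $D(\sigma)\ll(\log x)^{4+\eps}$ by \eqref{e:logD} and \eqref{e:abel}. The second assertion now follows from \eqref{e:pointwise}.
\end{proof}

\subsection{Divisor-bounded coefficients}
Here we replace Theorem~\ref{thm:corr} by a consequence of Henriot's uniform version \cite{Henriot} of the Nair--Tenenbaum theorem. If $w$ is multiplicative and $0\le w\le\tau_k$, then for $X\ge2$ and $1\le h\le X$,
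\begin{equation}\label{e:henriot}
\sum_{n\le X}w(n)w(n+h)\ll_k\frac{hX}{(\log X)^2}\exp\Bigl(2\sum_{p\le X}\frac{w(p)}p\Bigr).
\end{equation}
His dependence on $h$ is much better than this, but the factor $h$ suffices.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Write $A(X)=\sum_{p\le X}|a_p|^2/p$, and let $0<\sigma\le1$. Since $|a_p|\le k$, splitting the sum at $e^{1/\sigma}$ and using \eqref{e:logD} and Mertens' estimates gives
\begin{equation}\label{e:AD}
e^{A(X)}\ll D(\sigma)(1+\sigma\log X)^{k^2}.
\end{equation}
As $2|a_p|\le\frac12|a_p|^2+2$, the right side of \eqref{e:henriot} with $w(n)=|a_n|$ is $O(hXe^{A(X)/2})$. The terms $n\le h$ contribute $O(h)$ to $C_h(\sigma)$. Summing the others dyadically, we obtain
\[
C_h(\sigma)\ll h+hD(\sigma)^{1/2}\sum_{l\ge1}2^{-l\sigma}(1+l\sigma)^{k^2/2}\ll h\sigma^{-1}D(\sigma)^{1/2}.
\]
Now \eqref{e:laplace} gives $\sigma D(\sigma)\ll\sigma^{-1}D(\sigma)^{1/2}$. Hence $D(\sigma)\ll\sigma^{-4}$ and $C_h(\sigma)\ll h\sigma^{-3}$. With $\sigma=1/\log x$, the two assertions follow from \eqref{e:AD} and \eqref{e:pointwise}.
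\end{proof}

\subsection{Zeros on the line \texorpdfstring{$\Re(s)=1$}{Re(s)=1}}

\begin{proof}[Proof of Corollary~\ref{cor:zeros}]
Let $m_\gamma$ be the order of $F$ at $1+i\gamma$, taken negative at a pole. Since $\theta<\frac12$, we have $\log F(s)=\sum_pa_pp^{-s}+O(1)$ for $\Re(s)>1$. Therefore, as $\sigma\to0^+$,
\[
\Re\sum_p\frac{a_p}{p^{1+\sigma+i\gamma}}=-m_\gamma\log\frac1\sigma+O_\gamma(1).
\]
Let $\mathcal G\subset\R$ be finite, and put $B=\sum_{\gamma\in\mathcal G}m_\gamma^2$ and $\rho(p)=-\sum_{\gamma\in\mathcal G}m_\gamma p^{-i\gamma}$. Then
\[
\Re\sum_p\frac{a_p\rho(p)}{p^{1+\sigma}}=B\log\frac1\sigma+O_{\mathcal G}(1),
\qquad
\sum_p\frac{|\rho(p)|^2}{p^{1+\sigma}}=B\log\frac1\sigma+O_{\mathcal G}(1).
\]
The second formula holds because $\zeta(1+it)$ is finite and nonzero for $t\ne0$. The Cauchy--Schwarz inequality and \eqref{e:abel} give $B^2\le4B$, so $B\le4$ for every finite set $\mathcal G$.
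\end{proof}

\end{document}
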